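# Perturbed polyhedra and beta polytopes: polynomial diameter

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a polyhedron in $\mathbb R^d$ defined by $n$ arbitrary normalised inequalities, and add independent Gaussian noise of standard deviation $\sigma$ to the coefficients. We prove that, with high probability, the graph of the perturbed polyhedron has diameter at most $(n/\sigma)^C$, where $C$ is an absolute constant. Thus the polynomial Hirsch conjecture holds in the smoothed model of Spielman and Teng. Earlier polynomial bounds in this model concern the optima of prescribed objective functions, or a large subset of the vertices. We also show that the facet–ridge graph of a beta polytope spanned by $n$ points has diameter at most $n^C$ with high probability, uniformly in the dimension. This includes convex hulls of random points on the sphere or in the ball. The proof decomposes the sample along the affine hull of a face and then raises the dimension one independent coordinate at a time.

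## 1. Introduction and main results

### 1.1. Introduction

Take $n$ independent uniform points $X_1,\ldots,X_n$ on the unit sphere in $\mathbb R^d$ and form the polyhedron $\{x:\langle X_i,x\rangle\le 1 \text{ for all } i\}$. How many edges are needed to walk from one of its vertices to another? Does a number polynomial in $n$ suffice for *every* pair of vertices? Is the same true for a small random perturbation of an arbitrary polyhedron?

Write $\operatorname{diam}P$ for the diameter of the graph formed by the vertices and bounded edges of a polyhedron $P$. Santos [16] disproved Hirsch's conjecture that $\operatorname{diam}P\le n-d$ for $d$-polytopes with $n$ facets. The *polynomial Hirsch conjecture* asks for any bound polynomial in $n$ and $d$. The general upper bounds are exponential in $d$, by Larman [13], or quasi-polynomial, of the form $n^{O(\log d)}$, by Kalai and Kleitman [11] and Todd [18].

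Random polyhedra have been studied mainly in connection with the simplex method. Borgwardt [5] treated rotationally invariant constraints. Spielman and Teng [17] treated Gaussian perturbations of arbitrary constraints, and their estimates were improved in [1, 8, 19]. These works give a path of polynomial expected length between the optima of two objective functions chosen independently of the noise. This does not bound the diameter, because there may be exponentially many vertices, some with exponentially small normal cones.

Two results come closest to a bound on the diameter. Narayanan, Shah and Srivastava [14] showed that a suitably normalised and perturbed polytope has a set of vertices of polynomial diameter which carries most of a certain curvature measure. Bonnet, Dadush, Grupel, Huiberts and Livshyts [4] considered a Poisson sample of expected size $n\ge2^{\Omega(d)}$ on the sphere. They obtained the lower bound $\Omega(dn^{1/(d-1)})$ and the upper bound $O(d^2n^{1/(d-1)}+d^54^d)$. To the best of our knowledge, no polynomial bound covering all vertices was known in the smoothed model, or in the spherical model with $n$ polynomial in $d$.

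We prove such bounds in three settings.

- (a) All coefficients of the inequalities are perturbed by Gaussian noise.
- (b) The right-hand sides equal $1$ and only the normal vectors are perturbed.
- (c) The normal vectors are independent and beta distributed.

There is no restriction on the size of $n$ relative to $d$ beyond $n>d$, and the polyhedra may be unbounded.

### 1.2. Main results for perturbed polyhedra

Throughout, $n>d\ge2$, and $C$ denotes an absolute constant which may differ between statements.

**Theorem 1.1** (Smoothed polynomial Hirsch conjecture). *Let $\sigma,\varepsilon\in(0,1]$, and let $(\bar a_i,\bar b_i)\in\mathbb R^d\times\mathbb R$, $i=1,\ldots,n$, have Euclidean norm at most $1$. Put $(a_i,b_i)=(\bar a_i,\bar b_i)+\sigma g_i$ with independent standard Gaussian vectors $g_i$, and let*
$$P=\{x\in\mathbb R^d:\langle a_i,x\rangle\le b_i,\ i=1,\ldots,n\}.$$
*With probability at least $1-\varepsilon$, either $P$ is empty or*
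$$\operatorname{diam}P\le\Big(\frac{n}{\sigma\varepsilon}\Big)^{C}.$$

For right-hand sides equal to $1$, the exceptional probability is much smaller. Write $[X_1,\ldots,X_n]$ for the convex hull. For a polytope $Q$, let $\operatorname{diam}^*Q$ be the diameter of its facet–ridge graph.

**Theorem 1.2** (Perturbed point sets). *Let $\sigma\in(0,1]$ and $X_i=\bar X_i+\sigma g_i$, where $\|\bar X_i\|\le1$ and the $g_i$ are independent standard Gaussian vectors in $\mathbb R^d$. With probability at least $1-n^{-d}$, both*
$$\operatorname{diam}\{x:\langle X_i,x\rangle\le1,\ i=1,\ldots,n\}\qquad\text{and}\qquad\operatorname{diam}^*[X_1,\ldots,X_n]\tag{1.1}$$
*are at most $(n/\sigma)^C$.*

Both graphs have at most $n^d$ nodes, so their expected diameters are polynomial as well.

### 1.3. Main results for beta polytopes

The *beta distribution* on $\mathbb R^d$ with parameter $\beta>-1$ has density
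$$f_{d,\beta}(x)=\frac{\Gamma(\frac d2+\beta+1)}{\pi^{d/2}\Gamma(\beta+1)}(1-\|x\|^2)^\beta,\qquad\|x\|<1.$$
The value $\beta=-1$ stands for the uniform distribution on the sphere. The convex hull of an independent sample is a *beta polytope*.

**Theorem 1.3** (Beta polytopes). *Let $X_1,\ldots,X_n$ be independent and beta distributed in $\mathbb R^d$ with parameter $\beta\ge-1$. With probability at least $1-n^{-d}$, both diameters in (1.1) are at most $n^C$.*

### 1.4. Spherical noise

All three theorems follow by conditioning from one statement. For $a_i\in\mathbb R^d$, $b_i\in\{-1,1\}$ and $x=(x_0,x')\in\mathbb R\times\mathbb R^d$, define the *slacks* and their sum by
$$s_i(x)=b_ix_0-\langle a_i,x'\rangle,\qquad N(x)=s_1(x)+\cdots+s_n(x).$$
Put
$$\Pi=\{x\in\mathbb R^{d+1}:N(x)=1,\ s_i(x)\ge0\text{ for all }i\}.$$

**Theorem 1.4** (Spherical noise). *Let $H\ge n$ and fix the signs $b_i$. Let $a_1,\ldots,a_n$ be independent points in the unit ball. Suppose that for each $i<n$ the point $a_i$ is uniform on a sphere with some centre $\bar a_i$ and radius at least $1/H$. Call $\Pi$ thick if it contains a point all of whose slacks are at least $1/H$. Then*
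$$\mathbb P[\Pi\text{ is thick and }\operatorname{diam}\Pi>H^C]\le H^{-d}.$$

The proof adapts the method by which Kabluchko, Thäle and Zaporozhets [10] computed the expected $f$-vectors of beta polytopes. Building on the decomposition of Ruben and Miles [15], they project the sample along the affine hull of a face and obtain independent beta points again. They also *raise the dimension*, representing a random polytope as a projection of one in the next dimension.

Here the additional dimensions are found inside the polytope. Projection along a face is dual to restriction to a face of $\Pi$. Passing from a face of $\Pi$ to a face of one higher dimension reveals a new, conditionally independent beta coordinate of each remaining constraint. Theorem 3.3 shows that one such step is very likely either to join two given sets of vertices by a short path, or to increase greatly the weight of the vertices near one of them. A face of codimension proportional to $d$ offers enough steps for a union bound over all pairs of vertices.

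Three further ideas come from earlier work. Measuring a ball in the graph by the volume of its normal cones is due to Bonifas, Di Summa, Eisenbrand, Hähnle and Niemeier [3]. Leaving a small normal cone along a random ray, at logarithmic cost, is due to Dadush and Hähnle [7]. The observation that random right-hand sides make the edges of a shadow path long is due to Kelner and Spielman [12].

**Remark 1.5.** The exponent given by the proof is large, and we have not optimised it. The paths need not be monotone for any objective function. The theorems do not settle the polynomial Hirsch conjecture for unperturbed polyhedra.

### 1.5. Organization of the paper

Section 2 fixes notation and collects auxiliary facts. Section 3 analyses a single increase of the dimension. The main theorems are proved in Section 4.

## 2. Notation and facts from convex and stochastic geometry

### 2.1. General notation

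We write $\|\cdot\|$ for the Euclidean norm and $\pi_E$ for the orthogonal projection onto a subspace $E$. The all-ones vector is $\mathbf 1$, and $\mathbf 1_B$ is the indicator vector of a set $B$. The rows of a matrix $A$ indexed by $B$ form the matrix $A_B$. The set of constraints that are tight at a vertex $v$ is denoted by $B_v$.

### 2.2. Polyhedra and their graphs

By Larman's theorem [13], a $d$-polytope with at most $n$ facets has diameter at most $2^dn$. Unbounded polyhedra are reduced to polytopes by the next lemma.

**Lemma 2.1** (The facet at infinity). *Let $P=\{x\in\mathbb R^d:\langle a_i,x\rangle\le b_i,\ i\le n\}$ be non-empty. Suppose that any $d+1$ of the vectors $(b_1,-a_1),\ldots,(b_n,-a_n),(1,0)$ are linearly independent. Let $\bar P$ be a bounded base of the cone*
$$\{(x_0,x'):x_0\ge0,\ \langle a_i,x'\rangle\le b_ix_0\text{ for all }i\}.$$
*Then $\operatorname{diam}P\le n\operatorname{diam}\bar P$.*

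*Proof.* The polytope $\bar P$ is simple. Deleting its vertices with $x_0=0$ gives the graph of $P$. Each deleted vertex has exactly one neighbour with $x_0>0$, and in a path we replace it by that neighbour. The replacements of two adjacent deleted vertices lie in a common two-dimensional face of $P$, so their distance is at most $n$. $\square$

### 2.3. Beta, gamma and Gaussian distributions

Part (a) of the next lemma is a case of the projection property of beta distributions; see [9] and [10, Lemma 3.1]. Part (b) follows from rotational invariance.

**Lemma 2.2** (Projections and fibres). *Let $X$ be uniform on the unit sphere in $\mathbb R^d$, and let $E$ be a subspace of dimension $q\in\{1,\ldots,d-1\}$.*

- *(a) The point $\pi_EX$ has density $f_{q,(d-q)/2-1}$.*
- *(b) Given $\pi_{E^\perp}X$, the point $\pi_EX$ is uniform on a sphere in $E$ centred at the origin.*

For $q\le d-2$, the density in (a) is at most $(d/2\pi)^{q/2}$. In the setting of Theorem 1.4 it follows that
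$$\mathbb P[\|\pi_Ea_i-p\|\le r]\le(H^2r)^q\qquad(i<n,\ p\in E,\ r>0).\tag{2.1}$$

If $G$ is gamma distributed with shape $a$ and unit scale, Chernoff's bound gives
$$\mathbb P\big[G/a\notin[1/T,T]\big]\le2(e/T)^a,\qquad T\ge3.\tag{2.2}$$

Ball [2] proved that every convex set in $\mathbb R^q$ has Gaussian perimeter at most $4q^{1/4}$. Hence, for a standard Gaussian vector $g$ and a closed convex set $Q$,
$$\mathbb P[0<\operatorname{dist}(g,Q)<r]\le4q^{1/4}r.\tag{2.3}$$

### 2.4. Smooth densities

For a density $f$ on $\mathbb R^n$, put $f^\epsilon(\xi)=\inf\{f(\xi+h):\|h\|_\infty\le\epsilon\}$. We call $f$, or a random vector with density $f$, *$K$-smooth* if $f$ is Lipschitz, has compact support, and satisfies
$$\int f^\epsilon\ge1-K\epsilon\qquad\text{for all }\epsilon>0.$$
In this case $\|f(\cdot+h)-f\|_1\le2K\|h\|_\infty$, and therefore
$$\int|\partial_if|\le2K,\qquad i=1,\ldots,n.\tag{2.4}$$

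Suppose that $f$ is a unimodal density on $\mathbb R$ bounded by $D$. Passing to $f^\epsilon$ shortens each superlevel interval by at most $2\epsilon$, so $\int f^\epsilon\ge1-2D\epsilon$. A product of $n$ such densities, each Lipschitz with compact support, is thus $2nD$-smooth. Applying an invertible affine map to a random vector multiplies the smoothness constant by at most the $\ell_\infty$ operator norm of the inverse of its linear part.

## 3. Raising the dimension

### 3.1. Random rays in a normal fan

Let $Y\subset\mathbb R^n$ be a polytope, let $p\in\mathbb R^n$, and let $\xi$ be a random vector with a density. As $t>0$ increases, the minimisers of $\langle p+t\xi,\cdot\rangle$ on $Y$ almost surely trace an edge path. A *crossing* is a pair $(t,z)$ such that the minimisers at time $t$ form an edge, with edge vector $z$. Each edge is counted with one orientation.

**Lemma 3.1** (Energy of the crossings). *Suppose that the density $f$ of $\xi$ is Lipschitz, has compact support and satisfies (2.4). Let $\psi\ge0$ be a measurable function on $(0,\infty)$. Assume that all minimisers have maximum norm at most $G$ whenever $\psi(t)>0$ and $\xi\in\operatorname{supp}f$. Then*
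$$\mathbb E\sum_{(t,z)}\psi(t)\frac{\|z\|^2}{|\langle z,\xi\rangle|}\le2nKG\int_0^\infty\psi(t)\,\frac{dt}t.$$

*Proof.* The sums below run over the edges of $Y$. Let $W_z$ be the cone of objectives minimised on a given edge with vector $z$, and let $f_t$ be the density of $p+t\xi$. The map $(b,t)\mapsto\xi=(b-p)/t$ on $W_z\times(0,\infty)$ has Jacobian $t^{-n}|\langle z,\xi\rangle|/\|z\|$. By the area formula, the expectation is at most
$$\int_0^\infty\psi(t)\sum_z\|z\|\int_{W_z}f_t\,d\mathcal H^{n-1}\,dt.$$

The function $\varphi(b)=\min_{y\in Y}\langle b,y\rangle$ is concave and piecewise linear. Its distributional Laplacian is $-\sum_z\|z\|\,\mathcal H^{n-1}|_{W_z}$. Hence
$$\sum_z\|z\|\int_{W_z}f_t\,d\mathcal H^{n-1}=\int\langle\nabla f_t,\nabla\varphi\rangle\le\frac{2nKG}{t}$$
whenever $\psi(t)>0$. $\square$

Until the end of Section 4.5, $g$ denotes an auxiliary random vector whose coordinates are independent with density $(1-|x|)_+$. It satisfies (2.4) with $K=1$.

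**Corollary 3.2** (Euclidean length). *Let $Y\subset[0,G]^n$ and $0<\tau_0<1$. The path of minimisers of $\langle p+\tau g,\cdot\rangle$ on $Y$, for $\tau\ge\tau_0$, has expected Euclidean length at most*
$$2nG\big(\sqrt n\log(1/\tau_0)+\|p\|\big).$$
*It ends at the minimiser of $\langle g,\cdot\rangle$.*

*Proof.* At a crossing we have $\langle p+\tau g,z\rangle=0$, so $|\langle z,g\rangle|\le\|z\|\min\{\sqrt n,\|p\|/\tau\}$. Apply Lemma 3.1 with $\psi=\sqrt n$ on $[\tau_0,1]$, with $\psi(\tau)=\|p\|/\tau$ on $(1,\infty)$, and with $\psi=0$ elsewhere. $\square$

### 3.2. One additional dimension

Let $1\le\ell<n\le K$ and $K\ge15$, and put $L=K^{11}$. Consider an $n\times\ell$ matrix $A$ and a random vector $\xi\in\mathbb R^n$ with the following properties.

- **(R1)** The set $R=\{x:Ax\le\mathbf 1\}$ is bounded. At each of its vertices, exactly $\ell$ entries of $\mathbf 1-Ax$ vanish and the others lie in $[e^{-K},K]$.
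- **(R2)** The vector $\xi$ is $K$-smooth and $\|\xi\|_\infty\le1/(4n)$.

Then $R$ is the facet $t=0$ of the almost surely simple polyhedron
$$\widehat R=\{(x,t):t\ge0,\ Ax\le\mathbf 1+t\xi\}.$$
The *weight* of a vertex is the absolute determinant of its tight constraints. Thus $\mu(v)=|\det A_{B_v}|$ for a vertex $v$ of $R$, and $\mu(w)=|\det(A_{B_w},\xi_{B_w})|$ for a vertex $w$ with $t>0$. The weight of a set of vertices is the sum of their weights.

For a set $U$ of vertices of $R$, let $U^+$ be the set of vertices of $\widehat R$ with $0<t\le1$ at graph distance at most $L$ from $U$.

**Theorem 3.3** (Connection or growth). *Let $U_1,U_2$ be fixed non-empty sets of vertices of $R$. With probability at least $1-1/K$, at least one of the following holds:*

- *(a) $\mu(U_i^+)\ge K\mu(U_i)$ for some $i\in\{1,2\}$;*
- *(b) the graph distance between $U_1$ and $U_2$ in $\widehat R$ is at most $4nL$.*

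*Proof.* Let $U$ be one of the two sets, and let $h$ be the support function of $R$. The measure $e^{-h(c)}dc$ gives mass $\mu(v)$ to the normal cone of a vertex $v$. Restrict this measure to the normal cones of the vertices in $U$, normalise it, and sample $c$ from it independently of $\xi$ and $g$.

Equivalently, choose $v\in U$ with probability proportional to $\mu(v)$ and put $c=A^{\mathsf T}y^0$, where $y^0$ has independent standard exponential entries on $B_v$ and vanishes elsewhere. In particular, $h(c)=\|y^0\|_1$ has mean $\ell$.

Along an edge of $R$ leaving $v$, the released slack grows by at least $e^{-K}$, while every slack changes by at most $K$. Hence
$$\text{all entries of }AA_{B_v}^{-1}\text{ have absolute value at most }Ke^K.\tag{3.1}$$

*The vertical path.* For $t\in[0,1]$, let $x(t)$ maximise $\langle c,\cdot\rangle$ on $R_t=\{x:Ax\le\mathbf 1+t\xi\}$. Almost surely $c$ lies in no hyperplane spanned by rows of $A$. Then $x(t)$ is unique, and $(x(t),t)$ moves along edges of $\widehat R$, starting at $v$.

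The dual problem is to minimise $\langle\mathbf 1+t\xi,y\rangle$ subject to $y\ge0$ and $A^{\mathsf T}y=c$. Comparing a dual optimum $y$ with $y^0$ gives
$$\Big(1-\frac1{2n}\Big)\|y\|_1\le h(c).\tag{3.2}$$
Let $w$ be a vertex of $\widehat R$ on this path with $t>0$. By complementary slackness, the dual optima at its level form the segment
$$\{y\ge0:A^{\mathsf T}y=c,\ \operatorname{supp}y\subset B_w\}.\tag{3.3}$$
Let $z$ be the difference of its endpoints, which is almost surely non-zero. Define
$$\mathcal E_w(c)=\frac{\|z\|^2}{|\langle z,\xi\rangle|},\qquad\mathcal E(c)=\sum_w\mathcal E_w(c),$$
where the sum runs over these vertices.

By (R1) and (3.1), the path has no vertex with $0<t\le e^{-3K}$. Apply Lemma 3.1 to the convex hull of the vertices of the dual polyhedron, with $G=2h(c)$ and with $\psi$ the indicator of $[e^{-3K},1]$. Averaging over $c$ gives $\mathbb E\mathcal E(c)\le12K^4$. Consequently,
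$$\mathbb P[\mathcal E(c)>K^7]\le12K^{-3}.\tag{3.4}$$

*The horizontal path.* On $R_1$, follow the maximisers of $c+\tau A^{\mathsf T}g$ for $\tau\ge0$. This path starts at $x(1)$ and ends at a vertex depending only on $\xi$ and $g$. We show that it is unlikely to have more than $L$ vertices. Put $\tau_0=e^{-5K}$.

Let $u$ be normal to a hyperplane spanned by rows of $A$. Given $v$, the variable $\langle c,u\rangle$ has density at most $1/\|A_{B_v}u\|_\infty$. By (3.1),
$$|\langle A^{\mathsf T}g,u\rangle|\le n^2Ke^K\|A_{B_v}u\|_\infty.$$
There are at most $2^n$ such hyperplanes. The probability that the maximiser changes during $[0,\tau_0]$ is therefore at most $2^{n+1}\tau_0n^2Ke^K\le K^{-3}$.

For $\tau\ge\tau_0$, the slack vector $\mathbf 1+\xi-Ax$ minimises $\langle y^0+\tau g,\cdot\rangle$ over a polytope contained in $[0,3K]^n$. By Corollary 3.2, the Euclidean length $\Lambda$ of its path satisfies $\mathbb E\Lambda\le36K^4$.

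Let $Z$ be the number of vertices on this part of the path. Let $Z_\epsilon$ count those whose non-zero slacks are all at least $\epsilon$. Along each edge some positive slack drops to zero, so $Z_\epsilon\le1+\Lambda/\epsilon$.

Fix $c$ and $g$. Up to null sets, a basis $B$ occurs on the path exactly when it is feasible and the ray of objectives meets the interior of the cone spanned by its rows. The second condition does not involve $\xi$. If $B$ is feasible for $\xi$, then for $\xi+\epsilon\mathbf 1_{B^c}$ it is feasible with all other slacks at least $\epsilon$. Let $f$ be the density of $\xi$. Making this translation separately for each $B$ gives
$$\int Zf^\epsilon\le\int Z_\epsilon f.$$
With $\epsilon=K^{-4}$ we obtain
$$\mathbb P[Z>L]\le K\epsilon+\frac{1+36K^4/\epsilon}{L}\le38K^{-3}.$$

Call $c$ *good* if $\mathcal E(c)\le K^7$ and its whole horizontal path has at most $L$ vertices. By (3.4) and the last two probability estimates, $c$ fails to be good with probability at most $51K^{-3}$. By Markov's inequality, outside a set of pairs $(\xi,g)$ of probability at most $204K^{-3}\le1/K$, the good objectives have mass at least $\mu(U_i)/2$ for both $i=1,2$. Fix such a pair.

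*Vertices of small energy.* We claim that for every vertex $w$ of $\widehat R$ with $0<t\le1$ and every $\alpha>0$,
$$\int\mathbb 1\{w\text{ is on the vertical path of }c,\ \mathcal E_w(c)\le\alpha\}\,e^{-h(c)}dc\le\frac n2\,\alpha\,\mu(w).\tag{3.5}$$
Let $q$ be the vector of signed maximal minors of $A_{B_w}$. Then
$$A_{B_w}^{\mathsf T}q=0,\qquad|q_i|=|\det A_{B_w\setminus\{i\}}|,\qquad\mu(w)=|\langle q,\xi_{B_w}\rangle|.$$
The segment (3.3) has endpoints $y$ and $y+rq$ for some $r>0$, and $\mathcal E_w(c)=r\|q\|^2/\mu(w)$. There are indices $i,k$ with $q_i>0>q_k$ such that $y_i=0$ and $y_k=r|q_k|$.

For fixed $i$ and $k$, parametrise $c$ by the $\ell$ coordinates of $y$ in $B_w\setminus\{i\}$. The Jacobian is $|q_i|$. Put $r_0=\alpha\mu(w)/\|q\|^2$. The condition $\mathcal E_w(c)\le\alpha$ forces $y_k\le r_0|q_k|$. By (3.2), the pair $(i,k)$ contributes at most
$$|q_i|\,r_0|q_k|\Big(1-\frac1{2n}\Big)^{-(\ell-1)}\le2r_0|q_i||q_k|.$$
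The sum over $i$ and $k$ is at most $r_0\|q\|_1^2/2\le nr_0\|q\|^2/2$. This proves (3.5).

*Conclusion.* Suppose that for one of the two sets, say $U$, every good objective has at least $L$ vertices with $t>0$ on its vertical path. One of the first $L$ of them has energy at most $K^7/L=K^{-4}$, and it belongs to $U^+$. Summing (3.5) over $U^+$ yields
$$\frac{\mu(U)}2\le\frac n2K^{-4}\mu(U^+),$$
which implies (a).

Otherwise, each set has a good objective with fewer than $L$ such vertices. Follow its vertical path and then its horizontal path. The two horizontal paths end at the same point. Each vertex of $R_1$ lies on an edge of $\widehat R$, and we replace it by the lower endpoint of that edge. The replacements of adjacent vertices lie in a common two-dimensional face of $\widehat R$, so their distance is at most $n$. We obtain a walk from $U_1$ to $U_2$ of length at most $2(L+nL)$, which proves (b). $\square$

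## 4. Proofs

Sections 4.1–4.5 take place in the setting of Theorem 1.4. By Larman's bound we may assume that $d\ge64$. By conditioning we may assume that $a_n$ is deterministic. Put $w_i=(b_i,-a_i)$ and $m=\lfloor d/8\rfloor$. Then $m\ge d/9$ and $m-1\ge d/12$.

### 4.1. Quantitative general position

For $J\subset\{1,\ldots,n-1\}$, let $E_J$ be the linear subspace parallel to $\operatorname{aff}(b_ja_j:j\in J)$. The *dual basis of $J$* consists of the vectors $e_j\in\operatorname{lin}(w_i:i\in J)$, $j\in J$, with $s_i(e_j)=\mathbb 1\{i=j\}$ for $i\in J$.

**Lemma 4.1.** *There is an absolute constant $C_1\ge6$ such that, with $\delta=H^{-C_1}$, the following hold with probability at least $1-H^{-2d}$.*

- *(a) Any $d+1$ of the vectors $w_i$ have determinant at least $\delta^d$ in absolute value.*
- *(b) For every $J\subset\{1,\ldots,n-1\}$ with $|J|\le d/2$, the vectors of the dual basis have norm at most $1/\delta$.*
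- *(c) Every point of $\Pi$ has at most $9d/8$ slacks not exceeding $\delta$.*
- *(d) For every $J\subset\{1,\ldots,n-1\}$ with $m\le|J|\le2m$ and every $i\notin J\cup\{n\}$, we have $\|\pi_{E_J}(a_i-\bar a_i)\|\ge\delta$.*

*Proof.* Since $|b_i|=1$, a unit vector $x$ with $|s_i(x)|\le1/4$ for some $i$ satisfies $\|x'\|\ge1/2$.

(a) Expose the vectors one at a time, starting with $w_n$ if it is among them. The absolute determinant is the product of the distances $D_k$ of the $k$-th vector from the span of its predecessors. We have $D_1\ge1$. For $k\ge2$, test against a unit vector orthogonal to the predecessors. By (2.1), the conditional probability that $D_k\le r$ is at most $2H^2r$, so the conditional mean of $D_k^{-1/2}$ is at most $H^2$. By Markov's inequality, a given determinant violates (a) with probability at most $(H^2\delta^{1/2})^d$.

(b) The number $1/\|e_j\|$ is the distance of $w_j$ from the span of the other vectors indexed by $J$. If $|J|=1$, it is at least $1$. Otherwise, choose a subspace $V$ of dimension $\lceil d/2\rceil$ orthogonal to that span. On $V$ we have $\|x'\|\ge\|x\|/2$. If the distance is below $\delta$, then the projection of $a_j$ onto $\{x':x\in V\}$ lies within $2\delta$ of a point determined by $V$. This has probability at most $(2H^2\delta)^{d/2}$.

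(c) Points of $\Pi$ have norm at least $1/(2n)$. Take a $\delta$-net of the unit sphere in $\mathbb R^{d+1}$ with at most $(3/\delta)^{d+1}$ points. If (c) fails, some net point satisfies $|s_i|\le4n\delta$ for at least $9d/8-1$ indices $i<n$. For a given net point and a given set of indices, this has probability at most $(8nH^2\delta)^{9d/8-1}$. After summing over the net, the exponent of $\delta$ is $d/8-2\ge d/12$.

(d) Almost surely $\dim E_J=|J|-1$. By (2.1), a given pair $(J,i)$ violates (d) with probability at most $(H^2\delta)^{d/12}$.

In each case there are at most $H^{2d}$ choices of indices. The total failure probability is at most $H^{O(d)}\delta^{d/12}$, and a sufficiently large $C_1$ proves the lemma. $\square$

Denote the event in Lemma 4.1 by $\mathcal G$. Almost surely, $\Pi$ is empty or a simple $d$-polytope. At a vertex $v$, the slacks are proportional to the numbers $|\det((w_j)_{j\in B_v},w_i)|$, which are at most $2^d$. Thus, on $\mathcal G$,
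$$s_i(v)\ge(\delta/2)^d/n\qquad\text{for all vertices }v\text{ and all }i\notin B_v.\tag{4.1}$$

### 4.2. Fat faces

Call a set $J\subset\{1,\ldots,n-1\}$ *fat* if $|J|=2m$ and $\Pi$ contains a point whose slacks vanish on $J$ and are at least $\delta^3$ outside $J$.

**Lemma 4.2.** *Suppose that $\mathcal G$ holds and $\Pi$ is thick. Let $v,v'$ be vertices whose slack vectors are at Euclidean distance at most $\delta$. Then $B_v\cap B_{v'}$ contains a fat set.*

*Proof.* Lemma 4.1(c), applied at $v$, gives $|B_v\cup B_{v'}|\le9d/8$. We can therefore choose $I\subset(B_v\cap B_{v'})\setminus\{n\}$ with $|I|=\lfloor d/2\rfloor$.

Consider the polytope defined by $N=1$, by $s_i\ge0$ for $i\in I$, and by $s_i\ge\delta/H$ for $i\notin I$. If $x^*$ witnesses thickness, this polytope contains $(1-\delta)v+\delta x^*$. Hence it has a vertex $x$ with $\sum_{i\in B_v}s_i(x)\le\delta$.

Let $T$ be the set of its inequalities that are tight at $x$, so that $|T|\ge d$. All slacks of $x$ indexed by $T\cup B_v$ are at most $\delta$. Lemma 4.1(c) now gives $|B_v\setminus T|\le d/8$. Choose $J\subset I\cap T$ with $|J|=2m$.

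Using the dual basis of $I$, replace $x$ by
$$x+\frac{\delta^2}{2H^2}\sum_{j\in I\setminus J}e_j.$$
The slacks on $J$ remain zero, and those on $I\setminus J$ become at least $\delta^2/(2H^2)$. The others change by at most $\delta/(2H)$. The new value of $N$ is at most $2$. Dividing by it gives the required point, since $\delta^2/(4H^2)\ge\delta^3$. $\square$

### 4.3. Decomposition along a face

Fix a set $J\subset\{1,\ldots,n-1\}$ of size $2m$, and relabel so that $J=\{1,\ldots,2m\}$. Let $e_1,\ldots,e_{2m}$ be its dual basis. For $0\le k\le m$, put
$$J_k=\{k+1,\ldots,2m\},\qquad V_k=\{x:s_j(x)=0\text{ for }j\in J_k\},\qquad F_k=\Pi\cap V_k.$$
Write $E_k=E_{J_k}$. Let $\mathcal F_k$ be the $\sigma$-algebra generated by the points $a_j$, $j\in J$, and the projections $\pi_{E_k^\perp}a_i$, $i\notin J$. These $\sigma$-algebras increase with $k$. Since
$$V_k=\{(x_0,x'):x'\in E_k^\perp,\ x_0=\langle b_{2m}a_{2m},x'\rangle\},$$
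the restrictions of all slacks to $V_k$ are $\mathcal F_k$-measurable. So is the face $F_k$.

**Lemma 4.3** (The next coordinate). *Let $k<m$. Given $\mathcal F_k$, the variables $s_i(e_{k+1})$, $i\notin J\cup\{n\}$, are independent. Their densities are unimodal, Lipschitz and compactly supported. The $i$-th density is bounded by $2\sqrt d/\rho_i$, where $\rho_i=\|\pi_{E_k}(a_i-\bar a_i)\|$ is $\mathcal F_k$-measurable.*

*Proof.* Let $u$ be a unit vector in $E_k\cap E_{k+1}^\perp$. Since $e_{k+1}\in V_{k+1}$, we have $e'_{k+1}\in\alpha u+E_k^\perp$ for some $\alpha\in\mathbb R$. The vector $b_{2m}a_{2m}-b_{k+1}a_{k+1}$ lies in $E_k$, has norm at most $2$, and has scalar product $\pm1$ with $e'_{k+1}$. Hence $|\alpha|\ge1/2$.

Up to an $\mathcal F_k$-measurable summand, $s_i(e_{k+1})$ equals $-\alpha\langle a_i-\bar a_i,u\rangle$. By Lemma 2.2, the variables $\langle a_i-\bar a_i,u\rangle/\rho_i$ are conditionally independent with density $f_{1,(q-3)/2}$, where $q=\dim E_k\ge m\ge8$. This density is unimodal, Lipschitz and bounded by $\sqrt d$. $\square$

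### 4.4. Vertices of a fat face

From now on, $K=\delta^{-300}$ and $L=K^{11}$.

**Proposition 4.4.** *Fix $J$ as above and two $d$-element sets $B^1,B^2\supset J$. The following event has probability at most $H^{-6d}$: the event $\mathcal G$ holds, $J$ is fat, and $B^1,B^2$ are the tight sets of two vertices at distance greater than $5nL$ in $\Pi$.*

*Proof.* Let $\mathcal H_k$ be the event that all of the following hold:

- the set $J$ is fat, and $B^1,B^2$ are the tight sets of vertices $v^1,v^2$;
- the dual basis of $J$ satisfies the bound in Lemma 4.1(b);
- all the numbers $\rho_i$ in Lemma 4.3 are at least $\delta$;
- the vertices of $F_k$ satisfy (4.1).

This event belongs to $\mathcal F_k$ and contains the event in the proposition.

Let $o$ be the lexicographically smallest point witnessing that $J$ is fat. It is $\mathcal F_0$-measurable. Put $\eta=\delta^5$, and let $\gamma_i=s_i(o)$ for $i\notin J$ and $\gamma_i=\eta$ for $i\in J$. For a vertex $v$ of $\Pi$, define
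$$\bar\mu(v)=\frac{|\det((w_i)_{i\in B_v},\,w_1+\cdots+w_n)|}{\prod_{i\in B_v}\gamma_i}.$$
When the last vector is expanded, all non-zero terms have the same sign. On $\mathcal G$ we therefore have
$$\bar\mu(v)\ge\delta^d,\qquad\sum_v\bar\mu(v)\le n^{d+1}2^d\delta^{-5d}\le\delta^{-6d}.\tag{4.2}$$

For $r=1,2$, let $U_k^r$ be the ball of radius $kL$ around $v^r$ in the graph of $F_k$. These sets increase with $k$. The set $U_k^r$ and its weight are $\mathcal F_k$-measurable. Fix $k<m$, condition on $\mathcal F_k$, and assume $\mathcal H_k$. We apply Theorem 3.3 to the passage from $F_k$ to $F_{k+1}$.

*Coordinates.* Put $o_k=o+\eta(e_1+\cdots+e_k)$. Since $|s_i(e_j)|\le2/\delta$,
$$\Big|\frac{s_i(o_k)}{\gamma_i}-1\Big|\le\frac1{8n}\quad(i\notin J_k),\qquad|N(o_k)-1|\le\frac1{8n}.\tag{4.3}$$

The constraints $1,\ldots,k$ and $n$ receive no new randomness from Lemma 4.3. We compensate for this by a random shear. Let $\theta_0,\ldots,\theta_k$ be auxiliary independent variables with the symmetric triangular density on $[-1/(8n),1/(8n)]$, and put
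$$e=\eta e_{k+1}+\eta\sum_{j=1}^k\theta_je_j+\theta_0o.$$
Consider the points $o_k+x+te$, where $x\in V_k\cap\ker N$ and $t\in\mathbb R$. At such a point $s_{k+1}=\eta t$. For $i\notin J_k$ we have
$$\frac{s_i(o_k+x+te)}{s_i(o_k)}=1-(Ax)_i+t\xi_i,\qquad(Ax)_i:=-\frac{s_i(x)}{s_i(o_k)},\qquad\xi_i:=\frac{s_i(e)}{s_i(o_k)}.$$

Let $\widetilde N$ be the linear functional on $V_{k+1}$ that agrees with $N$ on $V_k$ and vanishes at $e$. The polyhedron $\widehat R$ associated with $A$ and $\xi$ is the section of the cone over $F_{k+1}$ by the hyperplane $\widetilde N=N(o_k)$. Its graph is thus a subgraph of the graph of $F_{k+1}$, and its facet $R$ corresponds to $F_k$.

*The hypotheses.* By (4.1) and (4.3), the non-zero slacks at vertices of $R$ lie between $(\delta/2)^d/(4n)$ and $2/\eta$. This gives (R1).

For $j\le k$ we have $\xi_j=\theta_j$. For $i\notin J$,
$$\xi_i=\xi_i^0+\frac{\gamma_i}{s_i(o_k)}\theta_0+\sum_{j=1}^k\frac{\eta s_i(e_j)}{s_i(o_k)}\theta_j,\qquad\xi_i^0:=\frac{\eta s_i(e_{k+1})}{s_i(o_k)}.\tag{4.4}$$
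The numbers $\eta|s_i(e_j)|/s_i(o_k)$ are at most $4\delta$. Together with (4.3), this gives $\|\xi\|_\infty\le1/(4n)$.

The number $\xi_n^0$ is constant under our conditioning. By Lemma 4.3, the other $\xi_i^0$ and the variables $\theta_0,\ldots,\theta_k$ are independent, with unimodal Lipschitz densities of compact support bounded by $\delta^{-7}$. The affine map from these variables to $\xi$ is triangular: from $\xi$ one recovers $\theta_1,\ldots,\theta_k$, then $\theta_0$ by (4.4) with $i=n$, and then the remaining $\xi_i^0$. The inverse of its linear part has $\ell_\infty$ operator norm at most $8$. By Section 2.4, $\xi$ is $16n\delta^{-7}$-smooth. This gives (R2).

*Comparison of weights.* Let $v$ be a vertex of $\widehat R$ with $0\le t\le1$. In the determinant defining $\bar\mu(v)$, the constraints in $J_{k+1}$ contribute a factor independent of $v$, and the other functionals may be restricted to $V_{k+1}$. The functional $N-(N(v)/\widetilde N(v))\widetilde N$ vanishes at $v$, so it is a linear combination of the tight constraints. It follows that
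$$\bar\mu(v)=\kappa\,\mu(v)\,\frac{N(v)}{\widetilde N(v)}\prod_{i\in B_v\setminus J_k}\frac{s_i(o_k)}{\gamma_i},$$
where $\kappa>0$ does not depend on $v$. Here $N(v)/\widetilde N(v)=1+tN(e)/N(o_k)$ and $|N(e)|\le1/(4n)$. By (4.3),
$$\tfrac12\kappa\mu(v)\le\bar\mu(v)\le2\kappa\mu(v).$$

*Iteration.* Theorem 3.3 now shows that on $\mathcal H_k$, with conditional probability at least $1-1/K$, one of the following occurs:

- (i) $\bar\mu(U_{k+1}^r)\ge(K/4)\,\bar\mu(U_k^r)$ for some $r\in\{1,2\}$;
- (ii) the sets $U_k^1$ and $U_k^2$ are at distance at most $4nL$ in $F_{k+1}$.

Both events belong to $\mathcal F_{k+1}$ and do not involve the auxiliary variables. Say that step $k$ *fails* if $\mathcal H_k$ holds and neither (i) nor (ii) occurs.

On the event in the proposition, (ii) never occurs, since it would give a path of length at most $2mL+4nL\le5nL$. By (4.2) and $K/4\ge\delta^{-280}$, alternative (i) occurs at most $d/40$ times for each $r$. Hence at least $m-d/20\ge d/20$ steps fail. By successive conditioning, this has probability at most
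$$2^mK^{-d/20}=2^m\delta^{15d}\le H^{-6d}.\qquad\square$$

### 4.5. Spherical noise

*Proof of Theorem 1.4.* There are at most $n^{3d}$ triples $(J,B^1,B^2)$. Thus, with probability at least $1-H^{-2d}-H^{-3d}\ge1-H^{-d}$, the event $\mathcal G$ holds and any two vertices whose tight sets share a fat set are at distance at most $5nL$. Fix such an outcome with $\Pi$ thick.

Identify $\Pi$ with the polytope of its slack vectors, which lies in $[0,1]^n$. Put $\tau_0=(\delta/2)^d/(3n)$. By (4.1), each vertex $v$ is the unique minimiser of $\langle\mathbf 1_{B_v}+\tau_0g,\cdot\rangle$. Corollary 3.2 joins $v$ to the minimiser of $\langle g,\cdot\rangle$ by an edge path of expected Euclidean length at most
$$2n^{3/2}\big(\log(1/\tau_0)+1\big)\le1/\delta.$$
Hence any two vertices are joined by an edge path of Euclidean length at most $2/\delta$.

This path may have many edges, so we shorten it. From the current vertex, go to the last vertex reached within Euclidean path length $\delta$. By Lemma 4.2, this move can be made with at most $5nL$ edges. Then traverse the next edge of the path, and repeat. There are at most $2\delta^{-2}+1$ rounds. Therefore
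$$\operatorname{diam}\Pi\le(2\delta^{-2}+1)(5nL+1)\le H^C.\qquad\square$$

### 4.6. Gaussian perturbations and beta polytopes

*Proof of Theorems 1.2 and 1.3.* In the Gaussian case, $\|g_i\|^2/2$ is gamma distributed with shape $d/2$. In the beta case, $\|X_i\|^2$ can be represented as a quotient of two dependent gamma variables with shapes $d/2$ and $d/2+\beta+1$; see [10, Lemma 3.2]. Apply (2.2) with $T=n^{12}$. Outside an event of probability at most $n^{-d}/2$, we have $n^{-6}\le\|g_i\|\le n^7$ for all $i$ in the first case, and $\|X_i\|/\|X_j\|\le n^{24}$ for all $i,j$ in the second.

Condition on these norms. The points are then independent and uniform on spheres. After a common rescaling, they satisfy the assumptions of Theorem 1.4 with $H=2n^{13}/\sigma$ and $H=n^{24}$, respectively.

Take all $b_i=1$. The point $(1/n,0)$ shows that $\Pi$ is thick, and $\Pi$ is combinatorially dual to $[X_1,\ldots,X_n]$. This bounds the second diameter in (1.1). For the first, add the constraint with $a_{n+1}=0$ and $b_{n+1}=1$, apply Theorem 1.4 again, and use Lemma 2.1. The total exceptional probability is at most $n^{-d}/2+2H^{-d}\le n^{-d}$. $\square$

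*Proof of Theorem 1.1.* Put $T=20n/\varepsilon$, $w_i=(b_i,-a_i)$ and $Q=[w_1,\ldots,w_n]+\mathbb R_+(1,0)$. With probability at least $1-\varepsilon/2$, we have
$$|b_i|\ge\sigma/T,\qquad\|a_i-\bar a_i\|\ge\sigma/T,\qquad\|g_i\|\le T\qquad(i\le n)\tag{4.5}$$
and
$$\operatorname{dist}(0,Q)\notin(0,\sigma/T).\tag{4.6}$$
Indeed, (4.5) fails with probability at most $2n/T+n(d+1)/T^2$. For (4.6), we use Gaussian perimeter, as is done for condition numbers in [6]. Condition on the differences between the $g_i$ and their mean. The set $Q$ is then a fixed convex set translated by a centred Gaussian vector with covariance $(\sigma^2/n)I$. By (2.3), condition (4.6) fails with probability at most $4n/T$.

Condition on the numbers $b_i$ and $\|a_i-\bar a_i\|$, and assume (4.5). With $\lambda=\sigma/(2T^2)$, define
$$\tilde a_i=\lambda a_i/|b_i|,\qquad\tilde b_i=\operatorname{sign}b_i\quad(i\le n),\qquad\tilde a_{n+1}=0,\qquad\tilde b_{n+1}=1.$$
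The points $\tilde a_1,\ldots,\tilde a_n$ are independent and uniform on spheres inside the unit ball, with radii at least $\sigma^2/(4T^4)$. Theorem 1.4 applies with $H=16(n+1)T^4/\sigma^2$. If $P\neq\varnothing$, the resulting polytope $\Pi$ is combinatorially equivalent to $\bar P$.

It remains to check thickness. Almost surely, if $P$ is non-empty then some point satisfies all its inequalities strictly, and hence $0\notin Q$. Under (4.6), there is a unit vector $x$ with $x_0\ge0$ and $\langle w_i,x\rangle\ge\sigma/T$ for all $i\le n$. Increase $x_0$ by $\sigma/(4T^2)$. At the point $(x_0,x'/\lambda)$, the new slacks are the numbers $\langle w_i,x\rangle/|b_i|$ and $x_0$. All of them lie in $[\sigma/(4T^2),\,4T^2/\sigma]$. Dividing by their sum shows that $\Pi$ is thick.

By Theorem 1.4 and Lemma 2.1, either $P=\varnothing$ or $\operatorname{diam}P\le nH^C$, outside an event of probability at most $\varepsilon/2+H^{-d}\le\varepsilon$. Enlarging $C$ completes the proof. $\square$
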